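# A short proof of global regularity and scattering for the energy-critical Maxwell–Klein–Gordon equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of the Krieger–Lührmann theorem: large solutions of the Maxwell–Klein–Gordon system on $\mathbb R^{1+4}$ are global, scatter, and obey Strichartz bounds depending only on the energy. The proof uses no profile decomposition, induction on energy, or null frame spaces. It does not assume the small-energy theorem.

## 1. Introduction

On $\mathbb R^{1+4}$ let $\Box=-\partial_t^2+\Delta$, $\mathcal D_\alpha=\partial_\alpha+iA_\alpha$, $F_{\alpha\beta}=\partial_\alpha A_\beta-\partial_\beta A_\alpha$ and $J_\alpha=\operatorname{Im}(\phi\overline{\mathcal D_\alpha\phi})$. The Maxwell–Klein–Gordon system is $\partial^\beta F_{\alpha\beta}=J_\alpha$, $\mathcal D^\alpha\mathcal D_\alpha\phi=0$. Write $A,J$ for the spatial parts, $\partial=\nabla_{t,x}$, and $\mathbb P$ for the Leray projection. In the Coulomb gauge $\operatorname{div}A=0$,
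$$
\begin{gathered}
\Box A=-\mathbb PJ,\qquad \Delta A_0=-J_0,\qquad \Delta\partial_tA_0=-\operatorname{div}J,\\
\Box\phi+2iA^\alpha\partial_\alpha\phi=i(\partial_tA_0)\phi+A^\alpha A_\alpha\phi .
\end{gathered}\tag{1.1}
$$
The conserved energy is $E=\int e\,dx$, where $e=\frac14\sum F_{\alpha\beta}^2+\frac12\sum|\mathcal D_\alpha\phi|^2$.

Write $u[t]=(u,\partial_tu)(t)$. Following [KL], smooth data are *admissible* if $A[0]$ is divergence free and $O(\langle x\rangle^{-3})$, and $\phi[0]$ and $F_{jk}[0]$ are Schwartz.

**Theorem.** *There is a function $K:(0,\infty)\to(0,\infty)$ with the following property. Admissible data of energy $E$ generate a unique global admissible solution of (1.1). If $2\le q\le\infty$, $2\le r<\infty$, $\frac1q+\frac3{2r}\le\frac34$ and $\gamma=2-\frac1q-\frac4r$, then*
$$\|(-\Delta)^{-\gamma/2}\partial(A,\phi)\|_{L^q_tL^r_x(\mathbb R^{1+4})}\le C_rK(E).$$
*In each time direction there are finite-energy free waves $f,g$ with $\|\partial(A-f,\phi-g)(t)\|_{L^2}\to0$.*

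### Previous work

Selberg [S] proved local well-posedness in $H^s$, $s>1$. Rodnianski and Tao [RT] treated small critical data in dimensions at least six. Krieger, Sterbenz and Tataru [KST] treated small energy in dimension four.

There are two known large-data proofs, both built on [KST] and its null frame spaces. Krieger and Lührmann [KL] proved the theorem above by a covariant profile decomposition and a Kenig–Merle rigidity argument. Independently, Oh and Tataru [OT1–OT3] proved global well-posedness and scattering for all finite-energy data. They used a local theory based on gauge patching, an induction on energy, and a blow-up analysis.

### What is new

The theorem is that of [KL]; the contribution is the proof. It has three new ingredients.

1. **The number of concentration events is bounded directly from conservation laws** (Section 2). This uses only weak limits. No energy-class solution, minimal solution or stationary profile has to be constructed.
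2. **A Gronwall inequality in frequency replaces induction on energy** (Section 6). Between concentration events, each frequency keeps its energy bound and is influenced essentially only by lower frequencies. Its squared norm grows at most linearly with theirs.
3. **Bernstein's inequality replaces null frame spaces** (Lemma 4.3). Two transversal waves can only exchange frequencies lying in a thin slab, which gives a gain. Nearly parallel waves are handled by the cancellation of Machedon and Sterbenz [MS].

We do not reprove the finite-energy well-posedness of [OT1–OT3], or the bounds for the auxiliary $S^1$ norm used there and in [KL].

The following ideas are borrowed, and are proved here in the form needed: energy dispersion and the frequency gap [ST, OT2]; the monotonicity formula in cones [ST, OT3]; the parametrix [RT, KST]; Strichartz estimates on cubes [KlT]; frequency envelopes [T1]; and the splitting of $A$ into free and nonlinear parts on subintervals [KL, OT2]. Bubble counting goes back to [B, N, T2]. For wave maps, Candy and Herr [CH] removed null frames by a different method, bilinear restriction.

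### Quoted results

Besides textbook facts, we use three results.

**(Q1)** [S, Theorem 1]. For $s>1$, (1.1) is locally well-posed for $(A,\phi)[0]\in H^s\times H^{s-1}$. This includes uniqueness, persistence of higher regularity, and an existence time depending only on the norm of the data.

**(Q2)** [KeT]. Suppose $U(t)$ is uniformly bounded on $L^2$ and $\|U(t)U(t')^*\|_{L^1\to L^\infty}\lesssim\kappa|t-t'|^{-3/2}$. Then $\|Ug\|_{L^2L^6}\lesssim\kappa^{1/3}\|g\|_2$ and $\|Ug\|_{L^{10/3}_{t,x}}\lesssim\kappa^{1/5}\|g\|_2$.

**(Q3)** [HHK, Section 2]. Let $U^p$ be the atomic space generated by the $L^2$-valued step functions $\sum1_{[t_{j-1},t_j)}g_j$ with $\sum\|g_j\|_2^p=1$. Let $V^2$ consist of right-continuous functions, normed by the supremum plus the $2$-variation. Then $U^2\subset V^2\subset U^{10/3}$. If $z'\in L^1(I;L^2)$ and $t_0\in\bar I$, then
$$\|1_Iz\|_{U^2}\lesssim\|z(t_0)\|_2+\sup_{\|v\|_{V^2}\le1}\Big|\int_I\langle z',v\rangle\,dt\Big|.$$

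Below, a *solution* is a smooth solution given by (Q1), of energy at most $E$. The Coulomb condition, Sobolev's inequality and the diamagnetic inequality $|\partial_\alpha|\phi||\le|\mathcal D_\alpha\phi|$ give, at each time,
$$\|\partial(A_\alpha,\phi)\|_2+\|(A_\alpha,\phi)\|_4+\|\Box(A,\phi)\|_{4/3}\lesssim_E1.\tag{1.2}$$

## 2. Counting bubbles

An *$\varepsilon$-bubble* is a triple $(t,x,R)$ with $\int_{B(x,R)}|\phi(t)|^2\ge\varepsilon^2R^2$. Its *window* is $[t-\varepsilon R,t+\varepsilon R]$. An interval is *$\varepsilon$-dispersed* if its interior contains no window.

**Proposition 2.1.** *Every compact interval of existence can be cut into at most $N(E,\varepsilon)$ intervals that are $\varepsilon$-dispersed.*

With $m_{\alpha\beta}$ the Minkowski metric, the stress tensor
$$T_{\alpha\beta}=F_{\alpha\gamma}F_\beta{}^\gamma+\operatorname{Re}(\mathcal D_\alpha\phi\overline{\mathcal D_\beta\phi})-m_{\alpha\beta}\big(\tfrac14F_{\gamma\delta}F^{\gamma\delta}+\tfrac12\mathcal D^\gamma\phi\overline{\mathcal D_\gamma\phi}\big)$$
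is divergence free, with $T_{00}=e$ and $|(T_{0j})_j|\le e$. So the energy in a ball expanding at speed at least one is nondecreasing.

Write $r=|x|$. For $0\le a<b$ and $\Lambda\ge1$,
$$\int_{a<r<b}\frac{|\phi|^2}{r^2}\lesssim\int_{a<r<\Lambda b}e+\frac E{\Lambda^2}.\tag{2.1}$$
To see this, apply the one-dimensional Hardy inequality to $|\phi|(r\omega)-|\phi|(\Lambda b\omega)$, and use $\int_{S^3}|\phi(\Lambda b\omega)|^2d\omega\lesssim E(\Lambda b)^{-2}$.

In the cone $r<t$ put $\rho=(t^2-r^2)^{1/2}$ and $X=\rho^{-1}(t\partial_t+x\cdot\nabla)$. In this section, $\perp$ denotes components orthogonal to the unit timelike vector $X$. The equations imply
$$\tfrac12\Box|\phi|^2=|\mathcal D_\perp\phi|^2-|\mathcal D_X\phi|^2,\qquad \partial_\alpha(F^{\alpha\beta}A_\beta)+J^\beta A_\beta=|F_\perp|^2-|\iota_XF|^2.\tag{2.2}$$

**Lemma 2.2.** *Consider solutions on $[1/k,k]$, with $k\to\infty$. Suppose that $e+|\phi|^2\to0$ in $L^1_{loc}(r>t>0)$, and that $\iota_XF\to0$ and $\mathcal D_X\phi+\phi/\rho\to0$ in $L^2_{loc}(r<t)$. Then, along a subsequence, $\phi\to0$ in $L^2_{loc}(t>0)$ and $e\to0$ in $L^1_{loc}(r<t)$.*

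*Proof.* By (1.2), we may assume that $A_\alpha$, $\phi$ and $|\phi|$ converge weakly in $H^1_{loc}(t>0)$ and strongly in $L^p_{loc}$ for $p<4$. The limit $h$ of $|\phi|$ vanishes outside the cone and satisfies $X(\rho^2h^2)=0$ inside. Thus $h=f/\rho$, where $f$ is a function on the hyperboloid $\mathbb H^4=\{\rho=1\}$. Since $h(1,\cdot)\in H^1_0(r<1)$, Hardy's inequality at the boundary gives
$$\int_{\mathbb H^4}f^2=\int_{r<1}h(1,x)^2(1-r^2)^{-3/2}dx<\infty .$$

Pass to the limit in the first identity of (2.2), using the diamagnetic inequality and weak lower semicontinuity. This gives $|\nabla_\perp h|^2\le\frac12\Box h^2+h^2/\rho^2$. Since $\Box=-\partial_\rho^2-4\rho^{-1}\partial_\rho+\rho^{-2}\Delta_{\mathbb H^4}$, this says
$$|\nabla f|^2\le\tfrac12\Delta_{\mathbb H^4}f^2+2f^2 .$$
Test with cutoffs to large balls having uniformly bounded Laplacian. We obtain $\int|\nabla f|^2\le2\int f^2$. The spectrum of $-\Delta_{\mathbb H^4}$ starts at $9/4$, so $f=0$. The same identity now gives $\mathcal D\phi\to0$ in $L^2_{loc}(r<t)$.

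Since $J_\alpha\to0$ in $L^1_{loc}(t>0)$, the weak limit of $F$ is a finite-energy vacuum Maxwell field supported in $r\le t$. It tends weakly to zero as $t\downarrow0$, so it vanishes. Hence $F^{\alpha\beta}A_\beta\to0$ in distributions. Also $|J^\beta A_\beta|\lesssim|\mathcal D\phi||\phi||(A_0,A)|\to0$ in $L^1_{loc}(r<t)$. The second identity of (2.2) therefore gives $F_\perp\to0$ in $L^2_{loc}(r<t)$. ∎

**Lemma 2.3.** *Given $E,\varepsilon,L$, there is $n$ with the following property. If a solution on $[1/n,1]$ satisfies*
$$\int_{t+1/n<r<n}e(t)\,dx\le\frac1n\qquad(1/n\le t\le1),\tag{2.3}$$
*then it has no $\varepsilon$-bubble $(1,x,R)$ with $B(x,R)\subset B(0,L)$.*

*Proof.* Suppose there is a counterexample for every $n$. By (2.1), for each fixed $b$,
$$\sup_t\int_{t+1/n<r<b}\big(e+|\phi|^2/r^2\big)\,dx\to0.\tag{2.4}$$

*Step 1: monotonicity.* For $0<s\le1$, define $\rho$ and $X$ with $t$ replaced by $\bar t=t+s$. Then $\partial_\alpha\rho=-X_\alpha$ and $\partial_\alpha X_\beta=(m_{\alpha\beta}+X_\alpha X_\beta)/\rho$, so
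$$\partial^\alpha(T_{\alpha\beta}X^\beta)=\rho^{-1}\big(|\iota_XF|^2+2|\mathcal D_X\phi|^2-|\mathcal D_\perp\phi|^2\big).$$
Together with (2.2), this shows that
$$\mathcal P_\alpha=T_{\alpha\beta}X^\beta+\frac{\operatorname{Re}(\bar\phi\mathcal D_\alpha\phi)}\rho+\frac{X_\alpha|\phi|^2}{2\rho^2}\quad\text{satisfies}\quad\partial^\alpha\mathcal P_\alpha=\frac{|\iota_XF|^2+|\mathcal D_X\phi+\phi/\rho|^2}\rho .$$
Let $\chi$ be a cutoff in $r-t$, equal to $1$ for $r\le t+s/4$ and to $0$ for $r\ge t+s/2$. Put $H_s(t)=\int\chi\mathcal P_0\,dx$. Terms containing a derivative of $\chi$ are controlled by (2.4). Thus, uniformly for $s,t_1,t_2$ bounded away from zero,
$$H_s(t_2)+\int_{t_1}^{t_2}\!\!\int\chi\,\partial^\alpha\mathcal P_\alpha=H_s(t_1)+o(1)\qquad(n\to\infty).\tag{2.5}$$

Let $e',T'_{0r}$ be $e,T_{0r}$ with $\mathcal D_r\phi$ replaced by $\mathcal D_r\phi+\phi/r$. Expanding both sides gives
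$$\mathcal P_0+r^{-3}\partial_r\Big(\frac{r^2\bar t|\phi|^2}{2\rho}\Big)=\frac1\rho\Big(\bar te'+rT'_{0r}+\frac{\bar t|\phi|^2}{2r^2}\Big)\ge\frac12\mathcal G,\qquad\mathcal G:=|\mathcal D_{\rm ang}\phi|^2+\frac{|\phi|^2}{r^2},$$
where $\mathcal D_{\rm ang}$ is the derivative tangent to the spheres $r=\text{const}$. Also $X_0<0$, and $\rho^2\ge st/2$ on $\operatorname{supp}\chi$. Therefore
$$\tfrac12\int\chi\mathcal G-o(1)\le H_s(t)\le C(st)^{-1/2}\int\chi\big(\bar te+x^jT_{0j}+|\phi||\mathcal D_0\phi|\big).\tag{2.6}$$
In particular $H_s(s)\lesssim E$. Hence the double integral in (2.5) over $[s,1]$ is at most $CE+o(1)$.

*Step 2: a good scale.* Let $s_k=k^{-2k}$. Take $n=n_k\gg1/s_k$ so large that all the errors above are below $1/k$ for parameters in $[s_k,1]$. Split $[s_k,1]$ into $k$ intervals $[\tau/k,k\tau]$. On one of them, say with $\tau=\tau_k$, the double integral for $s=s_k$ is $O_E(1/k)$.

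Rescale by $(A_\alpha,\phi)\mapsto\tau_k(A_\alpha,\phi)(\tau_k\,\cdot)$. This preserves the energy, (2.5) and (2.6). The shift becomes $s_k/\tau_k\le1/k$, so Lemma 2.2 applies. Let $\chi_0(x)$ be a cutoff equal to one on $r\le3$. Since the energy is bounded and $t^2-r^2$ vanishes on the cone, the function $W(t)=\int\chi_0(t^2-r^2)e\,dx$ tends to zero in $L^1(1,2)$. Moreover,
$$W'(t)=2\int\chi_0(te+x^jT_{0j})\,dx+o(1).$$
Averaging against a bump function in $t$, we find $t_k\in[1,2]$ at which
$$\int\chi_0\big(te+x^jT_{0j}+|\phi||\mathcal D_0\phi|\big)\le o(1).$$
By (2.4) and (2.6), $\limsup_kH_s(t_k)\lesssim s^{1/2}E$ for each fixed $s\in(0,1)$.

*Step 3: conclusion.* Undo the scaling and apply (2.5), with shift $s\tau_k\ge s_k$, from time $t_k\tau_k$ to time $1$. Since $s$ is arbitrary, (2.6) and (2.4) give $\int_{r<L}\mathcal G(1)\to0$.

Each sphere $r=\text{const}$ meets $B(x,R)$ in area $O(R^3)$. Hölder's inequality and the scale-invariant embedding $H^1\subset L^6$ on these three-dimensional spheres give
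$$\int_{B(x,R)}|\phi(1)|^2\lesssim R^2\int_{r<L}\mathcal G(1).$$
This is a contradiction. ∎

*Proof of Proposition 2.1.* It suffices to bound the number of bubbles with pairwise disjoint windows. Indeed, if a family of compact intervals has at most $N$ disjoint members, then some set of $N$ points meets every member. (Use the greedy algorithm for finite families and compactness in general.) We then cut at these points.

By (2.1), there is $\Lambda(E,\varepsilon)$ such that every bubble has energy $\gtrsim\varepsilon^2$ in $B(x,\Lambda R)$. Call two bubbles *far* if
$$|x_i-x_j|\ge|t_i-t_j|+\Lambda(R_i+R_j).$$
For a pairwise far family, the balls $\{t_j\}\times B(x_j,\Lambda R_j)$ lie on one $1$-Lipschitz graph $t=h(x)$. The energy flux through this graph has nonnegative density $e+T_{0j}\partial_jh$ and total at most $E$. Such a family therefore has $O(E/\varepsilon^2)$ members.

By Ramsey's theorem, it remains to bound families with no far pair. Disjointness of the windows gives $R_i+R_j\le|t_i-t_j|/\varepsilon$. Hence $B(x_j,R_j)\subset B(x_i,L|t_j-t_i|)$ for $i\ne j$, with $L=L(E,\varepsilon)$. Take $n$ from Lemma 2.3.

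Translate $(t_i,x_i)$ to the origin and put $g(t)=\int_{r<2nt}e(t)$. This function is nondecreasing and at most $E$. If $g(T)-g(T/2n^2)\le1/n$, then (2.3) holds after rescaling $T$ to $1$, by monotonicity of the energy in expanding balls. So $g(t_j)-g(t_j/2n^2)>1/n$ whenever $t_j>0$. The same argument works backward in time. Thus, for each $i$, the distances $|t_j-t_i|$ lie in at most $N_1(E,\varepsilon)$ dyadic ranges.

A set of reals with this property has at most $8^{N_1}$ elements. Otherwise, divide its convex hull into eight equal parts, keep the points in the most populated part, and repeat $N_1$ times. The successive diameters satisfy $0<D_{l+1}\le D_l/8$. A surviving point has a distance in each of the $N_1+1$ ranges $[D_l/2,D_l]$, a contradiction. ∎

## 3. Function spaces

Frequencies $\lambda,\mu,\nu$ are dyadic, $D=-i\nabla$, and $u_\lambda=P_\lambda u$ has Fourier support in $\lambda/2\le|\xi|\le2\lambda$. For three interacting frequencies, $m$ is the smallest, $M$ the largest, and $\varrho=m/M$. The two larger frequencies are comparable. The letter $\delta$ denotes a small positive absolute constant, which may decrease from line to line.

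Put $u^\pm=\frac12(|D|u\mp i\partial_tu)$. Then
$$|D|u=u^++u^-,\qquad\partial_tu=i(u^+-u^-),\qquad(\partial_t\mp i|D|)u^\pm=\pm\tfrac i2\Box u.$$
A *half-wave* of frequency $\lambda$ is a function on $\mathbb R^{1+4}$ with spatial Fourier support in $\lambda/4\le|\xi|\le4\lambda$, together with a sign $s$.

Let $\Pi_n^\mu$, $n\in\mathbb Z^4$, be a smooth Fourier partition of unity on cubes of side $2\mu$ centered at $\mu n$. Put $[u]_\mu^2=\sum_n\|\Pi_n^\mu u\|_{L^2L^6}^2$. For a half-wave define
$$
\begin{aligned}
\|u\|_T&=\|u\|_{L^\infty L^2}+\lambda^{-1/2}\|u\|_{L^{10/3}_{t,x}}+\sup_h\frac{\|u(\cdot+h)-e^{ish|D|}u\|_{L^2L^2}}{(|h|+\lambda^{-1})^{1/2}},\\
\|u\|_S&=\|u\|_T+\sup_{\mu\le\lambda}\frac{[u]_\mu}{\lambda^{1/2}\mu^{1/3}\log(2\lambda/\mu)},\\
y(u)&=\lambda^{-5/6}\|u\|_{L^2L^6},\qquad w(u)=\lambda^{-3/4}\|u\|_{L^4_{t,x}}.
\end{aligned}
$$
For a source $f$ of frequency $\lambda$, let $\|f\|_N=\sup|\iint f\bar v|$. The supremum is over half-waves of frequency $\lambda$ and either sign with $\|v\|_T\le1$. Thus $\|f\|_N\le\|f\|_{L^1L^2}$.

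For a frequency-localized function on $I\times\mathbb R^4$ write $\|u\|_{S(I)}=\sum_\pm\|1_Iu^\pm\|_S$, and similarly for $T(I)$. Write $\|f\|_{N(I)}=\|1_If\|_N$. All sources below, and at least one factor in each space-time integral, decay rapidly in time.

**Elementary properties.** Sharp cutoffs to time intervals, translations, and multipliers smooth at scale $\lambda$ are bounded on $T$ and $S$. Interpolation and Bernstein's inequality give
$$
\begin{gathered}
\lambda^{-5/12}\|u\|_{L^4L^3}+w(u)\lesssim\|u\|_T,\qquad w(u)^2\lesssim y(u)\|u\|_T,\\
y(u)\lesssim\|u\|_S\lesssim\|u\|_{L^\infty L^2}+\lambda^{1/2}\|u\|_{L^2L^2}.
\end{gathered}\tag{3.1}
$$
If the intervals $I_j$ partition $I$, then
$$\|u\|_{S(I)}^2\lesssim\sum_j\|u\|^2_{S(I_j)}.\tag{3.2}$$
For the difference term in the norm, this holds because at most two of the intervals contain $t$ or $t+h$.

**Free waves.** For $g$ of frequency $\lambda$ and $\mu\le\lambda$,
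$$\|e^{ist|D|}g\|_{L^{10/3}}\lesssim\lambda^{1/2}\|g\|_2,\qquad[e^{ist|D|}g]_\mu\lesssim\lambda^{1/2}\mu^{1/3}\|g\|_2.\tag{3.3}$$
This follows from (Q2); the kernel calculation is the case $\psi=0$ of Step 2 in Section 5. Summing along progressions of step $h$ shows $\|v(\cdot+h)-v\|_{L^2L^2}\le|h|^{1/2}\|v\|_{V^2}$. Hence, at frequency $\lambda$, $e^{ist|D|}V^2\subset T$ and $e^{ist|D|}U^2\subset S$. By (Q3),
$$\|u\|_{S(I)}\lesssim\sum_\pm\|1_Ie^{\mp it|D|}u^\pm\|_{U^2}\lesssim\|\partial u(t_0)\|_2+\|\Box u\|_{N(I)}.\tag{3.4}$$

**Modulation.** Let $Q_{<d}$ be a smooth cutoff to $|\tau-s|\xi||\le d$, and $Q_{\ge d}=1-Q_{<d}$. For $d\le\lambda$,
$$\|Q_{\ge d}u\|_{L^2L^2}\lesssim d^{-1/2}\|u\|_T,\qquad\|Q_{<d}\|_{T\to T}+\|Q_{<d}\|_{S\to S}\lesssim\log(2\lambda/d).\tag{3.5}$$
Indeed, $Q_{<d}u(t)$ is an average of $e^{ish|D|}u(t-h)$ at scale $|h|\sim1/d$. This gives the first bound, and controls the $L^\infty L^2$ and difference norms without loss. For the other norms, treat $Q_{\ge\lambda}u$ by (3.1). Each dyadic modulation piece between $d$ and $\lambda$ has the form $\int e^{it\tau}e^{ist|D|}g_\tau\,d\tau$ with $\int\|g_\tau\|_2d\tau\lesssim\|u\|_T$, so (3.3) applies.

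**Products.** Bernstein's inequality at the lowest of the three frequencies gives
$$\|P_\mu(u_{\lambda_1}v_{\lambda_2})\|_2\lesssim m^{2/3}\|u_{\lambda_1}\|_6\|v_{\lambda_2}\|_2.\tag{3.6}$$

**Angles.** Angles are measured between lines. For non-parallel $\eta,\xi$ we can write
$$1=\sum_{\theta\le1\text{ dyadic}}\ \sum_{k\in\Omega_\theta}p_k(\eta)q_k(\xi).\tag{3.7}$$
Here $p_k,q_k$ are real, even, homogeneous of degree zero, smooth at scale $\theta$, and supported within $O(\theta)$ of a line $\mathbb R\omega_k$. These sectors have bounded overlap, and $\angle(\eta,\xi)\sim\theta$ on the support of each product.

To construct (3.7), take partitions of unity $q^\theta_\omega$ on projective space, supported in balls $B(\omega,\theta)$. Take cutoffs $p^\theta_\omega$ equal to one on $B(\omega,10\theta)$ and supported in $B(\omega,20\theta)$. Then telescope $\sum_\omega p_\omega^\theta(\eta)q_\omega^\theta(\xi)$. Consecutive differences are sums of products $(p^\theta_\omega-p^{\theta/2}_{\omega'})(\eta)\,(q^\theta_\omega q^{\theta/2}_{\omega'})(\xi)$.

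We also write $p_k,q_k$ for the multipliers, and use three facts.

* **Sectors.** At frequency $\lambda$, such multipliers map $L^p$ to $L^q$ with norm $O((\lambda^4\theta^3)^{1/p-1/q})$ for $p\le q$. Also $\sum_k\|p_ku\|_p^p\lesssim\|u\|_p^p$ for $p\ge2$.
* **Null gain.** If $\operatorname{div}a=0$ and $a,u$ lie in the sector of $\omega_k$, then $a\cdot\nabla u=(\omega_k\cdot a)\partial_{\omega_k}u+a\cdot\nabla_{\omega_k^\perp}u$ gains a factor $\theta$ in all Lebesgue norms. This is because $\mathbb P(\eta)\omega_k=O(\theta)$ in the sector.
* **Resonance.** If $\xi_1+\xi_2=\xi_3$, Heron's formula gives, for all signs,
$$\big|\pm|\xi_1|\pm|\xi_2|\pm|\xi_3|\big|\gtrsim\frac{|\xi_1\wedge\xi_2|^2}{mM^2}.\tag{3.8}$$
So if the lowest frequency makes an angle $\sim\theta$ with another, the three modulations cannot all be below $d=cm\theta^2$, for a small fixed $c$.

## 4. Multilinear estimates

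**Lemma 4.1.** *Let $a,u,v$ be half-waves of frequencies $\lambda_1,\lambda_2,\lambda_3$, with $T$ norms at most one and $\operatorname{div}a=0$. Let $w=\min(w(a),w(u),w(v))$. Then*
$$\Big|\iint a\cdot\nabla u\,\bar v\Big|\lesssim\lambda_2\lambda_3\,\varrho^{1/7}w^\delta.$$

*Proof.* Scale to $M=1$. Integrating by parts, put the derivative on whichever of $u,v$ has lower frequency. It costs $\min(\lambda_2,\lambda_3)\sim\lambda_2\lambda_3$, a factor which we omit.

Apply (3.7) to the lowest-frequency factor and one other. The third factor then lies in an enlarged sector about $\omega_k$. For fixed $\theta$, put $d=cm\theta^2$. By (3.8), the integral is a sum of three terms. In each, one factor carries $Q_{\ge d}$ and the others carry $1$ or $Q_{<d}$.

Put the first factor in $L^2L^2$ and the others in $L^4L^3$, using Bernstein's inequality on the lowest frequency. Sum over $k$ at fixed time by Hölder's inequality. With the null gain, the bound is
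$$\theta\,(m^4\theta^3)^{1/6}d^{-1/2}\log^2(2/d)\sim\theta^{1/2}m^{1/6}\log^2(2/d).$$

Alternatively, use the space-time exponents $\frac73,\frac72,\frac72$. They interpolate $L^4$ with $L^2$ or with $L^{10/3}$, and $Q_{<d}$ has norm $O(d^{-C})$ on all these spaces. This gives the bound $d^{-C}w^{2/7}$. Take a geometric mean with small weight on the second bound, and sum over $\theta$. ∎

Lemma 4.1 does not suffice for a low-frequency potential acting on a high-frequency wave. For the rest of this section, $u,v$ are half-waves of frequency $\nu$ and signs $s_3,s_4$, with $T$ norms at most one. The potential $(a,a_0)$ has frequency $\mu\le2^{-10}\nu$, and $\operatorname{div}a=0$. Put
$$\mathcal I=\iint\big(a\cdot\nabla|D|^{-1}u-is_3a_0u\big)\bar v.$$
Then $\mathcal I=\sum_\theta\mathcal I_\theta$, where $\mathcal I_\theta$ is obtained by applying $p_k$ to the potential and $q_k$ to $u$, and summing over $k\in\Omega_\theta$.

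A source $(j,j_0)$ *generates* the potential given by the retarded solution of $\Box a=-\mathbb Pj$ and by $\Delta a_0=-j_0$.

**Lemma 4.2.** *(a) If $a$ is a free wave and $a_0=0$, then $|\mathcal I_\theta|\lesssim\theta^{1/2}\|\partial a\|_{L^\infty L^2}$.*

*(b) If $(j,j_0)$ generates the potential, then $|\mathcal I_\theta|\lesssim\theta^{1/2}\|(\mathbb Pj,j_0)\|_{L^1L^2}$.*

*Proof.* Scale to $\mu=1$. Put $d=c\theta^2$ and $\|b\|_Z=\int\sup_{k\in\Omega_\theta}\|p_kb(t)\|_\infty\,dt$.

By orthogonality of the sectors of $u$ and $v$, the fixed-time integral is at most a constant times $\sup_k(\theta\|p_ka\|_\infty+\|p_ka_0\|_\infty)\|u\|_2\|v\|_2$. In the term containing $a$, one factor has modulation $\gtrsim d$. If it is $u$ or $v$, use (3.5) and $\|p_ka\|_\infty\lesssim\theta^{1/2}\|a\|_6$. Hence
$$|\mathcal I_\theta|\lesssim\sum_\pm\big(\theta^{1/2}y(a^\pm)+\theta\|Q_{\ge d}a^\pm\|_Z\big)+\|a_0\|_Z.\tag{4.1}$$
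This proves (a).

For a generated potential and $d'\ge d$,
$$Q_{\ge d'}a^\pm(t)=\int h(d'(t-t'))\,e^{\pm i(t-t')|D|}\,\mathbb Pj(t')\,dt',$$
with $h$ bounded and rapidly decreasing. On a sector, $e^{it|D|}$ maps $L^p$ to $L^\infty$ with norm $O(\theta^{3/p}\langle dt\rangle^C)$. Therefore
$$\theta\|p_kQ_{\ge d'}a^\pm(t)\|_\infty\lesssim\theta^{3/p-1}\int d\,\langle d'(t-t')\rangle^{-2}\|p_k\mathbb Pj(t')\|_p\,dt'.\tag{4.2}$$
Take $p=2$ and $d'=d$. Together with (3.4) for $y(a^\pm)$ and Bernstein's inequality for $a_0$, this proves (b). ∎

Let $f,g$ be half-waves of frequencies $\lambda_1,\lambda_2$ and signs $s_1,s_2$. Define $(j,j_0)$ by applying $P_\mu$ to the bilinear expression in $f,\bar g$ with symbol
$$-\frac{(\xi_1+\xi_2,\ s_1|\xi_1|+s_2|\xi_2|)}{2|\xi_1||\xi_2|},\tag{4.3}$$
where $\xi_1,\xi_2$ are the frequencies of $f,g$. Summing over the half-waves of $\phi$ gives $P_\mu\operatorname{Im}(\phi\overline{\partial_\alpha\phi})$.

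**Lemma 4.3.** *Suppose $\|f\|_S,\|g\|_S\le1$. Put $y=\min(y(f),y(g))$, and let $m,M,\varrho$ refer to $\mu,\lambda_1,\lambda_2$. The potential generated by $(j,j_0)$ satisfies $|\mathcal I|\lesssim\varrho^\delta y^\delta$, uniformly in $\nu$.*

*Proof.* Scale to $\mu=1$, assume $\lambda_1\le\lambda_2$ by symmetry, and put $\ell=\log(2/\varrho)$. Since $\mathbb P$ annihilates gradients,
$$\mathbb Pj=iP_1\mathbb P\big(\nabla|D|^{-1}f\;\overline{|D|^{-1}g}\big).$$
Lemma 4.1 and (3.4) give
$$\|a^\pm\|_S\lesssim\varrho^{1/7}y^\delta.\tag{4.4}$$
Decompose $f,g$ into unit cubes. Only pairs of cubes at distance $O(1)$ contribute, and $[f]_1[g]_1\lesssim(\lambda_1\lambda_2)^{1/2}m^{1/3}\ell^2$. Use $L^6\times L^6$ for $\mathbb Pj$, and $L^\infty\times L^6$ for $j_0$. This gives
$$\|\mathbb Pj\|_{L^1L^3}+\|j_0\|_{L^1L^6}\lesssim(\lambda_2^{-1}+\lambda_1^{-1}m^{2/3})[f]_1[g]_1\lesssim m^{1/3}\ell^2.\tag{4.5}$$
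Without cubes, the left side is $O(\varrho^{-1}y)$. Thus (4.1), (4.4), and (4.2) with $p=3$ give
$$|\mathcal I_\theta|\lesssim\varrho^{-1}y^\delta.\tag{4.6}$$

We will truncate modulations twice. For $\kappa\le1$, replace $f,g$ by $Q_{<\kappa m}f,Q_{<\kappa m}g$. By (3.5) and (3.6), this changes $\mathbb Pj$ by
$$O\big(\kappa^{-1/2}\varrho^{1/6}\log(2/\kappa\varrho)\big)\quad\text{in }L^1L^2.\tag{4.7}$$
The same holds for $j_0$ if $\lambda_1\sim\lambda_2$. Lemma 4.2(b) handles these changes. The truncated waves still satisfy (4.4) and (4.5), up to two factors of $\log(2/\kappa\varrho)$.

*Step 1: a gain in the angle.* We claim
$$|\mathcal I_\theta|\lesssim\theta^{1/5}m^{1/7}\ell^4.\tag{4.8}$$
The $a_0$ term in (4.1) is $O(\theta^{1/2}m^{1/3}\ell^2)$. For $a$, truncate with $\kappa=\theta^{1/2}$, at an acceptable cost by (4.7). The term $\theta^{1/2}y(a^\pm)$ is acceptable by (4.4).

In the remaining term, split $Q_{\ge d}=Q_{\ge\kappa}+(Q_{<\kappa}-Q_{<d})$. For the first part, (4.2) with $p=3$ gains $d/\kappa\lesssim\theta^{3/2}$ over (4.5).

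In the second part, $f$, $g$ and the output all have modulation $O(\kappa)$. Suppose the output lies in the sector of $p_k$. By (3.8) and $mM^2\sim\lambda_1\lambda_2$, the component of $\xi_1$ orthogonal to $\omega_k$ is $O((\lambda_1\lambda_2\kappa)^{1/2})$. Insert this smooth cutoff on $f$. As in the null gain, the derivative in $p_k\mathbb Pj$ now costs only $(\lambda_1\lambda_2\kappa)^{1/2}$. Uniformly in $k$, the resulting source has $L^3_x$ norm at most a constant times
$$\kappa^{1/2}(\lambda_1\lambda_2)^{-1/2}\sum_{|n-n'|\lesssim1}\|\Pi^1_nf(t)\|_6\|\Pi^1_{n'}g(t)\|_6.$$
Now (4.2) gives $\theta^{1/4}m^{1/3}\log^4(2/\theta\varrho)$. This proves (4.8).

*Step 2: a gain in $\varrho$.* If $M\lesssim1$, summing (4.8) gives $|\mathcal I|\lesssim\varrho^\delta$. We prove the same bound when $\lambda:=\lambda_1\sim\lambda_2\gg1$.

By (3.6), $\|a_0\|_{L^2L^2}\lesssim\lambda^{-1/6}$. Use Lemma 4.1 and (4.4) for $a$, and $L^2L^3\times L^4L^3\times L^4L^3$ for $a_0$. This gives $|\mathcal I|\lesssim\nu\lambda^{-1/7}$, which suffices if $\nu\le\lambda^{1/10}$.

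Otherwise put $\kappa=\lambda^{-1/10}\ge1/\nu$. In view of (4.8), it suffices to prove
$$|\mathcal I_\theta|\lesssim\theta^{-C}\kappa^{1/3}\ell^4\qquad\text{when }\kappa\ll\theta^2.\tag{4.9}$$
Truncate $f,g$ to modulation below $\kappa$, using (4.7). Then truncate $u,v$ in the same way. This costs $\kappa^{-1/2}\|(a,a_0)\|_{L^2L^\infty}\lesssim\kappa^{-1/2}\lambda^{-1/7}\ell^2$, which is acceptable. From now on we use only the $L^\infty L^2$ norms of $u,v$.

If $s_1\ne s_2$, the source has modulation $\sim\lambda$, and the numerator of $j_0$ in (4.3) is $O(1)$. Hence (4.2) and (4.5) give $\|(a,a_0)\|_Z\lesssim\lambda^{-1}\ell^4$, which suffices. If $s_1=s_2$ but $s_3\ne s_4$, the integral vanishes, because the potential has time frequency $O(1)$ and $u\bar v$ has time frequency $\sim\nu$. So assume $s_1=s_2$ and $s_3=s_4$.

Fix one of the $O(\theta^{-3})$ indices $k$. Decompose $f,g,q_ku,v$ into unit cubes, and denote the pieces by $f_{n_1},g_{n_2},u_{n_3},v_{n_4}$. Only $|n_1-n_2|+|n_3-n_4|\lesssim1$ contributes. Put $\omega=s_1n_1/|n_1|$ and $\omega'=s_3n_3/|n_3|$. The space-time frequency $(\sigma,\eta)$ of the potential satisfies
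$$\sigma=\omega\cdot\eta+O(\kappa)=\omega'\cdot\eta+O(\kappa).$$
In particular, $\eta$ lies in a slab of width $O(\beta)$, where $\beta=\min(1,\kappa/|\omega-\omega'|)$.

Insert a smooth cutoff $\Xi$ to this region and to $|\eta|\sim1$. Since $\angle(\eta,\omega')\sim\theta$, we have $|\eta|^2-\sigma^2\gtrsim\theta^2$ on $\operatorname{supp}(\Xi p_k)$. In the coordinates $(\sigma-\omega'\cdot\eta,\eta)$, the cutoff is adapted to a box of size $\kappa\times\beta\times1\times1\times1$. Every unit-size symbol adapted to this box has a kernel satisfying
$$\|\mathcal K(t)\|_{L^{3/2}_x}\lesssim\beta^{1/3}\kappa\langle\kappa t\rangle^{-2}.\tag{4.10}$$

Freeze the symbol (4.3) at $\xi_1=\xi_2=n_1$, and the symbol of $\nabla|D|^{-1}$ at $n_3$. Up to a unimodular constant, the main term is
$$|n_1|^{-1}\iint(\Xi p_k\mathfrak m)(D_{t,x})\big(f_{n_1}\bar g_{n_2}\big)\;u_{n_3}\bar v_{n_4},$$
where
$$\mathfrak m=\frac{\omega\cdot\mathbb P(\eta)\omega'}{|\eta|^2-\sigma^2}-\frac1{|\eta|^2}=\frac{\omega\cdot\omega'-1+|\eta|^{-2}\big(\sigma^2-(\omega\cdot\eta)(\omega'\cdot\eta)\big)}{|\eta|^2-\sigma^2}.$$
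The last numerator, together with its derivatives at the scale of the box, is $O(|\omega-\omega'|^2+\kappa)$. Moreover,
$$(|\omega-\omega'|^2+\kappa)\,\beta^{1/3}\lesssim\kappa^{1/3}.$$
So the kernel is $O(\theta^{-C}\kappa^{1/3}\cdot\kappa\langle\kappa t\rangle^{-2})$ in $L^{3/2}_x$, uniformly in the cubes. The errors from freezing lack this cancellation. However, each has a multiplier of norm $O(\lambda^{-1}+\nu^{-1})=O(\kappa)$ on one input, so (4.10) suffices for them.

Convolution with $L^{3/2}$ maps $L^3$ to $L^\infty$. Summing over the cubes at fixed times bounds the total by
$$\theta^{-C}\kappa^{1/3}\lambda^{-1}\iint\kappa\langle\kappa(t-t')\rangle^{-2}\sum\|f_{n_1}(t')\|_6\|g_{n_2}(t')\|_6\sum\|u_{n_3}(t)\|_2\|v_{n_4}(t)\|_2\,dt'dt.$$
This is $\lesssim\theta^{-C}\kappa^{1/3}\lambda^{-1}[f]_1[g]_1$, which proves (4.9).

Thus $|\mathcal I|\lesssim\varrho^\delta$ in all cases. On the other hand, (4.6) and (4.8) give $|\mathcal I|\lesssim\varrho^{-1}y^\delta$. A geometric mean finishes the proof. ∎

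## 5. A large free potential

Lemma 4.2(a) is summable over $\mu$ only under an $\ell^1$ condition on $a$. The next estimate needs only the energy.

**Proposition 5.1.** *Let $a$ be a real, divergence-free free wave with $\|\partial a\|_2\lesssim_E1$, and let $G\ge G_0(E)$ be dyadic. Let $I$ be compact, and let $u\in C^2(I;L^2)$ have Fourier support in $\nu/2\le|\xi|\le2\nu$. Then, uniformly in $G$ and $I$,*
$$\|u\|_{S(I)}\lesssim_E\mathcal N:=\|\partial u\|_{L^\infty(I;L^2)}+\|(\Box+2ia_{\le\nu/G}\cdot\nabla)u\|_{N(I)}.$$

*Proof.* Scale to $\nu=1$ and fix a sign $s$. Constants may depend on $E$. We write $\operatorname{Op}$ for left quantization and $\|\cdot\|$ for the $L^2$ operator norm. Let $\chi$ be a real radial cutoff equal to one on $\frac13\le|\xi|\le3$ and supported in $\frac14\le|\xi|\le4$. For $G'\ge G$ and a tiny $\mu_0>0$, let
$$\Gamma=\{(\mu,\theta):\ \mu_0\le\mu\le1/G',\ \mu^{1/100}\le\theta\le1\}.$$

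*Step 1: the phase.* For $\omega=\xi/|\xi|$ put $L=\omega\cdot\nabla-s\partial_t$ and $\underline L=\omega\cdot\nabla+s\partial_t$. Let $\nabla_\perp,\Delta_\perp$ act orthogonally to $\omega$, so that $\Box=L\underline L+\Delta_\perp$. Define the real functions
$$\psi_{\mu,\theta}(t,x,\omega)=-\sum_{k\in\Omega_\theta}q_k(\omega)\,\underline L\Delta_\perp^{-1}p_k(\omega\cdot a_\mu),\qquad\psi=\sum_\Gamma\psi_{\mu,\theta}.$$
Then $\Box\psi_{\mu,\theta}=0$ and $L\psi_{\mu,\theta}=\sum_kq_k(\omega)p_k(\omega\cdot a_\mu)$.

By the null gain, the $k$th summand and its derivatives $(\theta\partial_\omega)^\beta$, $|\beta|\le10$, are bounded by a constant times $B_k=\mu^{-2}\theta^{-1}\sum_\pm\|p_ka_\mu^\pm(t)\|_\infty$. Applying $\partial$, $\nabla_\perp$ or $L$ multiplies this bound by $\mu$, $\mu\theta$ or $\mu\theta^2$, respectively. Put
$$\alpha_{\mu,\theta}(t)=\Big(\sum_kB_k^2\Big)^{1/2},\qquad\gamma(t)=\sum_\Gamma\mu\theta^{-10}\alpha_{\mu,\theta}(t).$$
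Bernstein's inequality, (3.3) and orthogonality give
$$\|\alpha_{\mu,\theta}\|_{L^\infty}\lesssim\theta^{1/2},\qquad\|\alpha_{\mu,\theta}\|_{L^2}\lesssim(\mu\theta)^{-1/2},\qquad\|\gamma\|_{L^2\cap L^\infty}\lesssim G'^{-1/4}.\tag{5.1}$$

For every symbol $p$,
$$\|\operatorname{Op}(\psi_{\mu,\theta}\,p)\|\lesssim\alpha_{\mu,\theta}(t)\|\operatorname{Op}(p)\|,\tag{5.2}$$
and likewise for the derivatives above, with their extra factors. Indeed, a Fourier series in $\omega$ writes the $k$th summand as $\sum_{n\in\mathbb Z^3}b_{k,n}(x)e_{k,n}(\omega)$ on each of its two caps. Here $|b_{k,n}|\lesssim B_k\langle n\rangle^{-4}$, and $e_{k,n}$ is bounded and supported in an enlarged cap. The operator is $\sum b_{k,n}\operatorname{Op}(p)e_{k,n}(D)$, and Cauchy–Schwarz in $k$ gives (5.2).

*Step 2: kernel bounds.* Put $R(t)=\operatorname{Op}(e^{-i\psi}\chi)$ and $V(t)=R(t)e^{ist|D|}$. This step applies equally if the terms of $\psi$ are multiplied by constants in $[0,1]$.

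Let $\Psi=\psi(t,x,\omega)-\psi(t',x',\omega)$, $\tau=t-t'$ and $z=x-x'$. For $1\le|\beta|\le10$,
$$|\partial_\omega^\beta\Psi|\lesssim\sum_{\mu\le1}\mu^{-|\beta|/100}\min\big(1,\mu(|\tau|+|z|)\big)\lesssim(1+|\tau|+|z|)^{|\beta|/100}.$$
If $\tau=0$, then also $|\partial_\omega^\beta\Psi|\lesssim\gamma(t)|z|$ for $0\le|\beta|\le10$. Ten integrations by parts show that
$$\Big|\int e^{iz\cdot\xi}(e^{-i\Psi}-1)\chi^2d\xi\Big|\lesssim\gamma(t)\langle z\rangle^{-8}.$$
With (5.2), this gives
$$\|RR^*-\chi(D)^2\|\lesssim\gamma,\qquad\|R\|\lesssim1,\qquad\|\partial_tR\|+\|[\nabla,R]\|\lesssim\gamma.\tag{5.3}$$
So the commutator of $R$ with translation by $z$ is $O(\gamma|z|)$. Its commutator with a bump multiplier at scale $\kappa$ is therefore $O(\gamma/\kappa)$.

Let $\kappa\le1$ and $U=V\Pi_n^\kappa$. The kernel of $U(t)U(t')^*$ is a constant times
$$\int e^{i(z\cdot\xi+s\tau|\xi|)}e^{-i\Psi}(\chi\Pi^\kappa_n)^2\,d\xi.$$
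We claim it is $O(\kappa|\tau|^{-3/2})$. If $|\tau|\le\kappa^{-2}$, the trivial bound $\kappa^4$ suffices. Suppose $|\tau|>\kappa^{-2}$.

* If $|z|\le|\tau|/2$, integrate twice by parts in $|\xi|$, on which $\Psi$ does not depend. This gives $\kappa^2\tau^{-2}$.
* If $|z|>|\tau|/2$, each $\omega$-derivative of the amplitude costs $O(|z|^{1/2})$. Four integrations by parts show that the directions at distance $2^l|z|^{-1/2}$ from $\pm z/|z|$ contribute $O(2^{-l}|z|^{-3/2})$ to the spherical integral. The central caps have area $O(|z|^{-3/2})$. The radial integration then gives the factor $\kappa$.

By (Q2) and the atomic structure of $U^p$,
$$\sum_n\|V\Pi_n^\kappa v\|^2_{L^2L^6}\lesssim\kappa^{2/3}\|v\|^2_{U^2},\qquad\|Vv\|_{L^{10/3}}\lesssim\|v\|_{V^2}.\tag{5.4}$$

*Step 3: modulation.* We claim
$$\|\chi(D)Vv\|_T\lesssim\|v\|_{V^2}.\tag{5.5}$$
Only the difference norm remains. It suffices to show that $\|\chi(D)(V(t+h)-e^{ish|D|}V(t))\|$ is $O(d^{-1/2})$ in $L^2_t$, where $d=(1+|h|)^{-1}$.

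Define $\psi_1,V_1$ by keeping only the terms of $\psi$ with $\mu\theta^2<d$. Integrating along the segment from $\psi_1$ to $\psi$ and using (5.2) gives
$$\|V-V_1\|\lesssim\sum_{\mu\theta^2\ge d}\alpha_{\mu,\theta}.$$
By (5.1), this is $O(d^{-1/2})$ in $L^2_t$. Next,
$$\Box V_1=\operatorname{Op}\Big(\big(2|\xi|L\psi_1-L\psi_1\underline L\psi_1-|\nabla_\perp\psi_1|^2\big)e^{-i\psi_1}\chi\Big)e^{ist|D|}.\tag{5.6}$$
Its norm is $\lesssim\sum_{\mu\theta^2<d}(\mu\theta^2+\gamma\mu\theta)\alpha_{\mu,\theta}$, which is $O(d^{1/2})$ in $L^2_t$.

By (5.3), the operator $W=\frac12\chi(D)(V_1-is|D|^{-1}\partial_tV_1)$ equals $\chi(D)V_1+O(\gamma)$. It satisfies $(\partial_t-is|D|)W=\frac{is}2\chi(D)|D|^{-1}\Box V_1$. So $\|W(t+h)-e^{ish|D|}W(t)\|$ is $O(|h|d^{1/2})$ in $L^2_t$. This proves (5.5).

*Step 4: the equation.* Take an annular cutoff $\tilde\chi$ equal to one on $\frac14\le|\xi|\le4$, and put
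$$H=2i\sum_\Gamma\sum_k(p_ka_\mu)\cdot\nabla q_k\tilde\chi(D)=\operatorname{Op}(\mathfrak h),\qquad\mathfrak h=-2|\xi|L\psi\,\tilde\chi.$$
Fourier inversion in $\xi$ writes $H=\int b_z(t,x)e^{iz\cdot D}dz$ with $|b_z|\lesssim\gamma\langle z\rangle^{-10}$. Hence
$$HR-\operatorname{Op}(\mathfrak he^{-i\psi}\chi)=\int b_z\,[e^{iz\cdot D},R]\,dz=O(\gamma^2).$$
Combining this with (5.6) for the full phase gives
$$\|(\Box+H)V(t)\|\lesssim\gamma(t)^2.\tag{5.7}$$

Put $f=\Box u+H^*u$, so that $f=\chi(D)f$. The operator $2ia\cdot\nabla$ is symmetric, and Lemma 4.2(a) bounds the pairs $(\mu,\theta)$ omitted from $\Gamma$. Frequencies below $\mu_0$ contribute $O(|I|\mu_0\|u\|_{T(I)})$ in $L^1L^2$, which is negligible for small $\mu_0$. Thus
$$\|f\|_{N(I)}\lesssim\mathcal N':=\mathcal N+\big(G^{-1/200}+\log(G'/G)\big)\|u\|_{T(I)}.$$

*Step 5: reconstruction.* Define $\zeta=(2is)^{-1}\big(V^*\partial_tu-(\partial_tV)^*u\big)$. Then
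$$2is\,\zeta'=-V^*f+\big((\Box+H)V\big)^*u.$$
By (Q3), (5.5) and (5.7), $\|1_I\zeta\|_{U^2}\lesssim\mathcal N'$. By (5.3), $\zeta=V^*u^s+O_{L^2}(\gamma\mathcal N)$, and therefore
$$u^s=\chi(D)V\zeta+O_{L^2}(\gamma(t)\mathcal N)\quad\text{on }I.$$
The error is $O(\mathcal N)$ in $S$, by (3.1).

First take $G'=G$. Then (5.5), for both signs, gives $\|u\|_{T(I)}\lesssim\mathcal N+G^{-1/200}\|u\|_{T(I)}$. For large $G$, we get $\|u\|_{T(I)}\lesssim\mathcal N$.

To estimate $[1_Iu^s]_\kappa$, take instead $G'=\max(G,\kappa^{-16})$. Then $\mathcal N'\lesssim\log(2/\kappa)\mathcal N$. Commuting the $O(\kappa^{-4})$ multipliers $\Pi_n^\kappa$ through $R$ costs $O(\kappa^{-3}\|\gamma\|_{L^2}\mathcal N')=O(\kappa\mathcal N')$. Now (5.4) gives $[1_Iu^s]_\kappa\lesssim\kappa^{1/3}\log(2/\kappa)\mathcal N$. ∎

## 6. Dispersed intervals

The *envelope* of a solution at time $t_0$ is
$$c_\lambda=\sup_\mu\,\min(\lambda/\mu,\mu/\lambda)^{1/100}\,\|\partial(A_\mu,\phi_\mu)(t_0)\|_2.$$
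In this section and the next, the subscripts $\lambda,\mu,\nu$ always denote frequencies. By (1.2), $\sum c_\lambda^2\le C_E$.

**Proposition 6.1.** *There are $\varepsilon(E)>0$ and $B(E)$ with the following property. If $I$ is compact and $\varepsilon$-dispersed, and $c$ is the envelope at an endpoint $t_0$, then*
$$\|(A_\lambda,\phi_\lambda)\|_{S(I)}\le Bc_\lambda,\qquad\|\Box(A_\lambda,\phi_\lambda)\|_{N(I)}\lesssim_E\Big(1+\sum_\mu c_\mu\Big)c_\lambda.\tag{6.1}$$

*Proof.* We may assume that the solution is nonzero and that $t_0$ is the left endpoint. The quantity $\sup_\lambda c_\lambda^{-1}\|(A_\lambda,\phi_\lambda)\|_{S([t_0,t])}$ is continuous in $t$ and is $O(1)$ as $t\downarrow t_0$. This follows from smoothness, (1.2), and the qualitative bound $c_\lambda\gtrsim\min(\lambda,\lambda^{-1})^{1/100}$. So we may assume the first bound in (6.1) with $2B$ in place of $B$.

Choose a dyadic $G\sim\log(1/\varepsilon)$. In Steps 1–3, constants may depend on $E$ and $B$. Throughout, $o(1)$ tends to zero as $\varepsilon\to0$ with $E,B$ fixed. Norms are taken on $I$.

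*Step 1: a small norm.* If $\operatorname{dist}(t,\partial I)>\varepsilon/\lambda$, then no $(t,x,1/\lambda)$ is a bubble, so $\|\phi_\lambda(t)\|_\infty\lesssim\varepsilon\lambda$. By (1.2), $\|\partial_t^2\phi_\lambda\|_\infty\lesssim\lambda^3$. Taylor's formula gives $\|\phi_\lambda^\pm(t)\|_\infty\lesssim\varepsilon^{1/2}\lambda^2$ when $\operatorname{dist}(t,\partial I)>2\varepsilon^{1/2}/\lambda$. Interpolate there with $L^{10/3}$, and use (1.2) on the two short remaining intervals. The result is
$$w(1_I\phi_\lambda^\pm)\lesssim\varepsilon^{1/12}.\tag{6.2}$$

*Step 2: perturbative terms.* Apply (3.6) to $P_\mu(\phi_{\lambda_1}\overline{\partial\phi_{\lambda_2}})$, with the factors in $L^2L^6$ and $L^\infty L^2$. Its $L^2L^2$ norm is $O(\mu^{1/2}\varrho^{1/6}c_{\lambda_1}c_{\lambda_2})$. By $L^4\times L^4$ and (6.2), it is also $O(\mu^{1/2}\varrho^{-1}\varepsilon^{1/12})$. Taking a geometric mean and summing gives
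$$\|P_\mu(\phi\overline{\partial\phi})\|_{L^2L^2}\lesssim\varepsilon^\delta\mu^{1/2}c_\mu.$$
This also controls $\nabla|\phi|^2$. Since $\|P_\mu(A_\alpha v_\lambda)\|_2\lesssim\min(\mu,\lambda)\|A_\alpha\|_4\|v_\lambda\|_2$, the same bound holds for $P_\mu J_\alpha$. Hence
$$\|P_\mu(|\phi|^2,\partial A_0)\|_{L^2L^2}\lesssim\varepsilon^\delta\mu^{-1/2}c_\mu,\qquad\|P_\mu(A_\alpha\phi)\|_{L^2L^2}\lesssim\varepsilon^\delta\mu^{-1/2}.\tag{6.3}$$
For the second bound, note that the first implies $\|P_\lambda A_0\|_{L^2L^6}\lesssim\lambda^{-1/6}c_\lambda$, and repeat the argument for $\nabla(A_\alpha\phi)$.

If $\Psi$ is one of the functions in (6.3) and $\Phi$ is $\phi$ or $A_\alpha$, then (3.6) gives
$$\|P_\nu(\Psi_\mu\Phi_\lambda)\|_{L^1L^2}\lesssim\varrho^{1/6}c_\lambda\,\mu^{1/2}\|\Psi_\mu\|_{L^2L^2}.\tag{6.4}$$
Therefore
$$\|P_\nu(A_\alpha|\phi|^2)\|_{L^1L^2}\lesssim\varepsilon^\delta c_\nu^2,\qquad\|P_\nu(i\phi\,\partial_tA_0+A^\alpha A_\alpha\phi)\|_{L^1L^2}\lesssim\varepsilon^\delta c_\nu.\tag{6.5}$$
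Lemma 4.1 and (6.2) bound the dyadic pieces of $\mathbb P\operatorname{Im}(\phi\overline{\nabla\phi})$ in $N$ by $\varepsilon^{\delta/12}\varrho^{1/7}c_{\lambda_1}^{1-\delta}c_{\lambda_2}$. Thus $\|\Box A_\nu\|_{N(I)}=o(1)c_\nu$. By (3.4), $\|A_\nu\|_{S(I)}\le Cc_\nu$ with an absolute constant $C$.

For $\phi$ we claim
$$\big\|(\Box+2iA^\alpha_{\le\nu/G}\partial_\alpha)\phi_\nu\big\|_{N(I)}=o(1)c_\nu.\tag{6.6}$$
Besides the terms in (6.5), there are two kinds of error.

* The terms $P_\nu(A_\mu^\alpha\partial_\alpha\phi_\lambda)$ with $\mu>\nu/G$. Here $\lambda,\nu\lesssim G\mu$. Lemma 4.1 with (6.2) for $A$, and (6.4) for $A_0$, bound their sum by $O(G\varepsilon^\delta c_\nu)$.
* The commutators $[P_\nu,A^\alpha_\mu]\partial_\alpha\phi$ with $\mu\le\nu/G$. Each is an average of products of translates of $\nu^{-1}\nabla A_\mu^\alpha$ and $\partial_\alpha\phi_\lambda$, with $\lambda\sim\nu$. The same estimates give $O((\mu/\nu)^{1/7}c_\nu)$, which sums to $O(G^{-1/7}c_\nu)$.

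This proves (6.6).

*Step 3: each frequency keeps its energy bound.* Write $b=A_{\le\nu/G}$, and let $f$ be the function estimated in (6.6). The term containing $A_0$ drops out of the energy identity, which reads
$$\frac d{dt}\Big(\frac12\|\partial\phi_\nu\|_2^2-\int ib\cdot\nabla\phi_\nu\,\bar\phi_\nu\Big)=-\int i\partial_tb\cdot\nabla\phi_\nu\,\bar\phi_\nu-\operatorname{Re}\int f\,\overline{\partial_t\phi_\nu}.$$
The correction on the left is $O(G^{-1}c_\nu^2)$, since $\|b\|_\infty\lesssim\nu/G$. By Lemma 4.1 and (6.6), the right side integrates to $O(G^{-1/7}c_\nu^2)+o(1)c_\nu^2$. So, for small $\varepsilon$,
$$\|\partial\phi_\nu\|_{L^\infty(I;L^2)}\le2c_\nu.\tag{6.7}$$

*Step 4: only lower frequencies matter.* From now on, constants depend on $E$ but not on $B$. For a subinterval $I'$ put
$$Y_\nu(I')=\sum_{\lambda<\nu}\sum_\pm y(1_{I'}\phi_\lambda^\pm)^2,\qquad\Sigma_\nu(I')=\sum_{\lambda<\nu}\|\phi_\lambda\|_{S(I')}^2.$$
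Note that $Y_\nu$ is the integral of a density in time.

Let $a$ be the free wave with the data of $A$ at the left endpoint of $I'$. By (1.2), Proposition 5.1 applies to $a$ and $u=\phi_\nu$. In view of (6.6) and (6.7), it remains to estimate the action on $\phi_\nu$ of $P_{\le\nu/G}(A-a,A_0)$. On $I'$, the potential $(A-a,A_0)$ is generated by $1_{I'}(J,J_0)$. Split this source into three parts.

* The cubic part contributes $o(1)c_\nu$, by Lemma 4.2(b) and (6.5).
* The quadratic terms with $\max(\lambda_1,\lambda_2)\ge\nu$ have $\varrho\le1/G$. They contribute $o(1)c_\nu$, by Lemma 4.3 and Schur's test.
* For $\lambda_1,\lambda_2<\nu$, Lemma 4.3, Schur's test and Hölder's inequality give $O\big(Y_\nu^{\delta/2}\Sigma_\nu^{1-\delta/2}\|\phi_\nu\|_{S(I')}\big)$.

Thus there is $C_0(E)$ such that, for small $\varepsilon$,
$$\|\phi_\nu\|_{S(I')}\le C_0c_\nu+C_0\,Y_\nu(I')^{\delta/2}\,\Sigma_\nu(I')^{1-\delta/2}\,\|\phi_\nu\|_{S(I')}.\tag{6.8}$$
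Choose $\eta(E)>0$ with $C_0\eta^{\delta/2}(4C_0^2C_E)^{1-\delta/2}\le\frac12$. Then
$$Y_\nu(I')\le\eta\quad\Longrightarrow\quad\|\phi_\lambda\|_{S(I')}\le2C_0c_\lambda\ \text{ for all }\lambda\le\nu.\tag{6.9}$$
Indeed, by (6.8) the conclusion holds at $\lambda\le\nu$ whenever $\Sigma_\lambda(I')\le4C_0^2C_E$. This is true for all sufficiently small $\lambda$ by the bootstrap assumption, and then for all $\lambda\le\nu$ by induction.

*Step 5: Gronwall's inequality in frequency.* Cut $I$ into at most $1+Y_\nu(I)/\eta$ intervals on which $Y_\nu\le\eta$. By (6.9), (3.1) and (3.2),
$$\sum_\pm y(1_I\phi_\nu^\pm)^2+\|\phi_\nu\|_{S(I)}^2\le C_1\big(1+Y_\nu(I)\big)c_\nu^2,\qquad C_1=C_1(E).$$
In particular,
$$1+Y_{2\nu}(I)\le\big(1+Y_\nu(I)\big)\big(1+C_1c_\nu^2\big).$$
Since $Y_\nu(I)\to0$ as $\nu\to0$, it follows that $1+Y_\nu(I)\le e^{C_1C_E}$ for every $\nu$. Hence
$$\|\phi_\nu\|_{S(I)}^2\le C_1e^{C_1C_E}c_\nu^2.$$
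This bound and the bound for $A$ do not depend on $B$. Choose $B$ larger than their combined constant, and then choose $\varepsilon$ small. This closes the bootstrap.

The bound for $\Box A_\lambda$ was proved in Step 2. For $\Box\phi_\lambda$, use (6.6) and the estimates of Step 4 with $I'=I$. The remaining free part $a$ contributes $O(c_\lambda\sum_\mu c_\mu)$, by Lemma 4.2(a). ∎

## 7. Proof of the theorem

Admissible data lie in $H^s\times H^{s-1}$ for every $s$, so (Q1) gives a unique maximal smooth solution. It remains admissible. Indeed, $\phi$ solves a linear wave equation whose coefficients have bounded derivatives, so weighted energy estimates keep $\phi[t]$ Schwartz. The same then holds for $F_{jk}[t]$, because $\Box F_{jk}=\partial_kJ_j-\partial_jJ_k$. Finally, $A_k[t]=\Delta^{-1}\partial_jF_{jk}[t]=O(\langle x\rangle^{-3})$.

Let $c$ be the envelope at time zero. The data are smooth, $A(0)\in L^2$ and $\partial_tA(0)\in L^{3/2}$. So $c_\lambda\lesssim\min(\lambda,\lambda^{-1})^{1/100}$, with a constant depending on the data. In particular, $\sum c_\lambda<\infty$.

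Let $I\ni0$ be a compact interval of existence. By Proposition 2.1, after also cutting at $0$, it consists of at most $N(E,\varepsilon(E))+1$ dispersed intervals. By Proposition 6.1, crossing one of them multiplies the envelope by at most $CB(E)$. Therefore
$$\|(A_\lambda,\phi_\lambda)\|_{S(I)}\le K_0(E)c_\lambda,\qquad\|\Box(A_\lambda,\phi_\lambda)\|_{N(I)}\le K_0(E)\Big(1+\sum_\mu c_\mu\Big)c_\lambda,\tag{7.1}$$
with $K_0$ independent of $I$.

**Global existence.** The first bound controls $\partial(A,\phi)$ in $H^{1/200}$. The $L^2$ norm of $(A,\phi)$ grows at most linearly. By (Q1), the solution is global.

**Strichartz bounds.** Interpolate between $L^\infty L^2$ and $L^2L^6$, and apply Bernstein's inequality. For all the stated exponents, (7.1) gives
$$\lambda^{-\gamma}\|\partial(A_\lambda,\phi_\lambda)\|_{L^qL^r(\mathbb R^{1+4})}\lesssim K_0(E)c_\lambda.$$
Since $q,r\ge2$ and $r<\infty$, the Littlewood–Paley and Minkowski inequalities sum these bounds in $\ell^2$. This proves the estimate with $K(E)=K_0(E)C_E^{1/2}$.

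**Scattering.** By (3.4) and the second bound in (7.1), each $e^{\mp it|D|}(A_\lambda,\phi_\lambda)^\pm$ has finite $2$-variation on $\mathbb R$. It therefore converges in $L^2$ in both time directions. These functions are bounded by a constant times $c_\lambda\in\ell^2$, so their sum over $\lambda$ also converges in $L^2$. The limits define the required finite-energy free waves. ∎
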